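\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fo}{f_{\mathrm o}}

\begin{document}

\title[Renormalization of $C^2$ unimodal maps]{Convergence of renormalization for $C^2$ unimodal maps of arbitrary combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The deep renormalizations of an analytic unimodal map with a quadratic critical point are asymptotically determined by its combinatorics. For period doubling, Chandramouli, Martens, de Melo and Tresser showed that this remains true for $C^2$ maps satisfying a Dini type condition and fails for $C^{1+Lip}$ maps. They left the class $C^2$ open. We remove both the Dini condition and the restriction on the combinatorics. Any two infinitely renormalizable $C^2$ unimodal maps with nondegenerate critical points and the same combinatorics, bounded or not, have renormalizations that are asymptotic in the $C^2$ metric. It is enough that the first derivative be Lipschitz and the second be continuous at the critical point. The main step is a proof of a priori bounds that does not require the deviation from a quadratic map to be summable over scales.
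\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Renormalization entered one-dimensional dynamics with the work of Feigenbaum \cite{Fe} and of Coullet and Tresser \cite{CT}, as an explanation of the universal geometry observed at the end of a period doubling cascade. The explanation requires that two maps with the same combinatorics approach each other under repeated renormalization. For analytic maps this is now completely understood. After the local theorem of Lanford \cite{La}, it was proved by Sullivan \cite{Su} and McMullen \cite{McM} for bounded combinatorics, by Hinkle \cite{Hi} for essentially bounded combinatorics, and by Lyubich \cite{L4} in general. See also \cite{AL}.

The results for finite smoothness that we know of concern bounded combinatorics. Hyperbolicity in $C^{2+\alpha}$ is treated by Davie \cite{Da} and by de Faria, de Melo and Pinto \cite{FMP}. Exponential convergence is proved in \cite{AMM} for $C^3$ maps, and by de Melo and Pinto \cite{MP} for maps $\phi(x^2)$ with $\phi$ a $C^2$ diffeomorphism. The latter authors point out that they cannot treat unbounded combinatorics.

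A general $C^2$ map is not of the form $\phi(x^2)$ with $\phi\in C^2$. Its deviation from a quadratic map tends to zero at the critical point, but need not be summable over scales, and then the classical control of cross ratios is lost. Chandramouli, Martens, de Melo and Tresser \cite{CMMT} studied this borderline for period doubling. They proved convergence under a summability condition, which defines their class $C^{2+|\cdot|}$, and left open even the uniqueness of the fixed point in $C^2$. We show that neither summability nor any condition on the combinatorics is needed.

\bigskip

A {\it unimodal map} is a $C^1$ map $f:[0,1]\to[0,1]$ with a single critical point $c\in(0,1)$, such that $f(c)=1$ and $f(1)=0$. It has a {\it renormalization of period} $p\ge2$ if some interval $V$ around $c$ satisfies $f^p(V)\subset V$ and $V,\dots,f^{p-1}(V)$ have disjoint interiors. It is {\it infinitely renormalizable} if there are infinitely many such periods $p_1<p_2<\cdots$. Then $R^nf$ is the restriction of $f^{p_n}$ to $[f^{2p_n}(c),f^{p_n}(c)]$, rescaled affinely to a unimodal map. Two such maps have the {\it same combinatorics} if their kneading sequences agree.

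Let $\mathcal U$ be the class of unimodal maps for which $Df$ is Lipschitz and $D^2f$, which is defined almost everywhere, has a nonzero limit at $c$. It contains every $C^2$ unimodal map with $D^2f(c)\ne0$. We write $\dist_k$ for the $C^k$ distance, with the essential supremum when $k=2$. The analytic period doubling fixed point is denoted by $f_*$.

\begin{thm}[\cite{CMMT}]\label{old}
If $f$ is an infinitely renormalizable $C^{2+|\cdot|}$ map of period doubling type, then $\dist_0(R^nf,f_*)\to0$.
\end{thm}

Our main result is the following.

\begin{thm}\label{main}
Let $f,\tilde f\in\mathcal U$ be infinitely renormalizable with the same combinatorics. Then
$$\lim_{n\to\infty}\dist_2(R^nf,R^n\tilde f)=0.$$
\end{thm}

One can take for $\tilde f$ a map in the full renormalization horseshoe of \cite{L4}. This gives:

\begin{cor}
The orbit of every infinitely renormalizable $f\in\mathcal U$ is asymptotic to an orbit in the analytic horseshoe. Every periodic point of $R$ in $\mathcal U$ is analytic. In particular, $f_*$ is the only $C^2$ period doubling fixed point with a nondegenerate critical point.
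\end{cor}

The examples of \cite{CMMT} show that Theorem \ref{main} is sharp in two respects. In $C^2$ the convergence can be arbitrarily slow. If the continuity of $D^2f$ at the single point $c$ is dropped, then period doubling renormalization already has infinite entropy.

The proof rests on the following a priori bounds. An open interval $W\ni c$ is {\it nice} if its endpoints have the same image and their orbit never enters $W$.

\begin{thm}\label{bounds}
Let $f\in\mathcal U$ be infinitely renormalizable. There is $C$ with the following property. Let $W$ be a sufficiently small nice interval, and let $f^N:T\to W$ be a branch of the first entry map with $T\cap W=\emptyset$. Then this branch has distortion at most $C$, and
$$\sum_{j=0}^{N-1}\frac{|f^j(T)|}{\dist(f^j(T),c)}\le C.$$
\end{thm}

Theorem \ref{bounds} is proved in \S\ref{apriori}. The idea is that an orbit passes through only one of two points with the same image. Hence, if the sum above is large at some scale, a large part of it is lost at the next scale, while only a bounded amount is added. This remains true when the distortion of the whole branch is not under control.

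In \S\ref{ql} we show that the limits of $R^nf$ are quadratic-like. The method, explicit real bounds followed by the Schwarz Lemma, is that of Levin and van Strien \cite{LS}. For unbounded combinatorics this does not finish the proof, because one renormalization can involve arbitrarily many iterates. As in \cite{L4} there are two cases. In \S\ref{small} we show that a small scaling factor makes the next renormalization almost a polynomial. This is a version for $\mathcal U$ of the starting condition of Jakobson and \'Swi\c atek \cite{JS} and Lyubich \cite{L1}. In \S\ref{parabolic} we treat the other case by parabolic limits, in the spirit of \cite{Hi}. The results on analytic maps that we use are listed at the beginning of \S\ref{parabolic}.

\section{Notation}

\begin{itemize}
\item $B_r=(-r,r)$, and $|T|$ is the length of an interval $T$. The $\delta$-scaled neighborhood of $T$ is its open $\delta|T|$-neighborhood.
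\item If $T=(a,b)$, then $\rho_T(x)=\frac1{x-a}+\frac1{b-x}$ is its hyperbolic density, and $\mathbb C_T=(\mathbb C\setminus\mathbb R)\cup T$.
\item The constants $C$, and those implicit in $\asymp$, may depend on the map.
\item $o(1)$ denotes a quantity that tends to zero uniformly as the scale under consideration tends to zero.
\end{itemize}
We refer to \cite{MS} for the standard facts on kneading theory and on maps with negative Schwarzian derivative.

Fix an infinitely renormalizable $\fo\in\mathcal U$ and put
$$H(x)=\operatorname{sign}(x-c)\sqrt{1-\fo(x)},\qquad u=1-H^{-1},\qquad f=H\circ\fo\circ H^{-1}.$$
Then $H$ is a $C^1$ diffeomorphism with $D^2H(x)=o(1/|x-c|)$. Extend $u$ affinely to a decreasing $C^1$ diffeomorphism of $\mathbb R$. The relation
$$u(f(x))=x^2$$
extends $f$ to an even map of $\mathbb R$, and we work with this map. Fix $r_*>1$ with $f^{-1}(B_{r_*})\subset B_{r_*}$.

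There is a concave increasing function $\eps$, with $\eps(0+)=0$, such that for $0<|x|<r_*$ and $b\ne x$
\begin{equation}\label{eps}
\left|\frac{D^2u(x)}{Du(x)}\right|\le\frac{\eps(|x|)}{|x|},\qquad
\left|\frac{Du(x)}{u(b)-u(x)}-\frac1{b-x}\right|\le\frac{\eps(|x|)}{|x|}.
\end{equation}
For the second inequality use $D^2u=o(1/|x|)$ when $|b-x|\le|x|/2$, and a concave modulus of continuity of $Du$ otherwise.

A {\it backward orbit} of $y$ is a sequence $y=y_0,y_1,\dots,y_N$ with $f(y_j)=y_{j-1}$ and $y_j\ne0$ for $j\ge1$. It determines inverse branches $g_j$ of $f^j$ with $g_j(y)=y_j$. Put $\hat g_j=u\circ g_j$, so that
$$\hat g_0=u,\qquad g_j=\pm\sqrt{\hat g_{j-1}}.$$
We say that $g_N$ and $\hat g_N$ are {\it defined on} $T\ni y$ if $\hat g_0,\dots,\hat g_{N-1}$ are positive on $T$. Set
$$t_j=\frac{|Dg_j(y)|}{|y_j|},\qquad S_N(y)=\sum_{j=1}^Nt_j,\qquad E_N(y)=\sum_{j=1}^N\eps(|y_j|)\,t_j .$$

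A radius $r>0$ is {\it nice} if $B_r$ is nice. A {\it landing orbit} for a nice $B_r$ is a backward orbit with $y\in B_r$ and $y_j\notin B_r$ for $j\ge1$. Its branches, the {\it landing branches}, are defined on $B_r$. The intervals $g_j(B_r)$, $j\ge0$, are pairwise disjoint.

Let $V_n=[-\beta_n,\beta_n]$ be the largest symmetric interval that defines the renormalization of period $p_n$. Then $f^{p_n}(\beta_n)=\pm\beta_n$, and $\beta_n$ is nice.

\begin{lem}\label{top}
No iterate of $f$ maps an interval $[0,b]$ monotonically into $[0,b]$ or $[-b,0]$. Moreover $\beta_n\to0$.
\end{lem}

\begin{proof}
The first statement holds because the critical orbit does not converge to a cycle. It implies that $0$ is interior to $f^{p_n}(V_n)$. Suppose that $V=\bigcap V_n$ is not a point. Its images have disjoint interiors and stay away from the critical point, in a region where $\log|D\fo|$ is Lipschitz. By the lemma of Denjoy and Schwartz \cite[I.2]{MS}, the iterates of some neighborhood of $f(V)$ also stay away from $0$. But this neighborhood contains $f(V_n)$ for large $n$.
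\end{proof}

\section{Distortion of cross ratios}

We need estimates whose error depends on one orbit only. Fix a base point $y$. For a monotone map $\varphi$ and points $a<b$ different from $y$, put
$$\kappa[\varphi](b)=\frac{D\varphi(y)}{\varphi(b)-\varphi(y)},\qquad
\Delta[\varphi](a,b)=\kappa[\varphi](a)-\kappa[\varphi](b).$$
The number $\kappa[\varphi](b)$ has the sign of $b-y$. We have $\kappa[u](b)\asymp1/(b-y)$ always, and $\kappa[u](b)=(1+o(1))/(b-y)$ when $y$ and $b$ tend to $0$.

\begin{lem}\label{mono}
Let $g_j$ be defined on an interval whose closure contains $a$ and $b$. Then, at $(a,b)$,
$$\Delta[g_j]\ge\Delta[\hat g_{j-1}],\qquad \Delta[\hat g_j]\ge\Delta[g_j]-2\eps(|y_j|)\,t_j.$$
\end{lem}

\begin{proof}
Since $\hat g_{j-1}=g_j^2$, we have
$$\kappa[g_j](b)-\kappa[\hat g_{j-1}](b)=\frac{Dg_j(y)}{g_j(y)+g_j(b)},$$
which is a decreasing function of $b$. The second inequality follows from \eqref{eps}.
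\end{proof}

Let $\varphi$ be $\hat g_{N-1}$ or $g_N$, defined on $T=(a,b)\ni y$, and let $E=E_{N-1}(y)$. Summing the Lemma gives a Schwarz Lemma with an error term,
\begin{equation}\label{schwarz}
|D\varphi(y)|\,\rho_{\varphi(T)}(\varphi(y))\le\kappa[u](b)-\kappa[u](a)+2E .
\end{equation}
Applied to the pairs $(z,b)$ and $(a,z)$, where $y<z<b$, it gives
\begin{equation}\label{two}
\kappa[u](z)-\kappa[u](b)-2E\le\kappa[\varphi](z)\le\kappa[u](z)-\kappa[u](a)+2E .
\end{equation}
There is a symmetric estimate for $z<y$.

\begin{lem}[Koebe Lemma]\label{koebe}
For each $\delta>0$ there is $K\ge1$ with the following property. Let $g_N$ be defined on the $\delta$-scaled neighborhood of a closed interval $T\subset[-1,1]$. Suppose that $|T|E_{N-1}(y)\le1/K$ for one point $y\in T$. Then for all $z\in T$ and $1\le j\le N$
$$\frac1K\le\frac{Dg_j(z)}{Dg_j(y)}\le K,\qquad\frac1K\le\frac{g_j(z)}{g_j(y)}\le K,\qquad t_j\le\frac K{|T|}.$$
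\end{lem}

\begin{proof}
Let $\eta=\eta(\delta)$ be small. If $|T|E_{j-1}(y)\le\eta$, then \eqref{two} and \eqref{schwarz} give
$$|g_j(z)-g_j(y)|\asymp|Dg_j(y)|\,|z-y|,\qquad |T|\,|Dg_j(y)|\le C|g_j(y)|,$$
because $g_j$ omits $0$. If also $|T|E_{j-1}(z)\le\eta$, the same holds with $y$ and $z$ exchanged. The conclusion for $j$ follows, with a constant $K_1(\delta)$. Since $\eps$ is concave, the conclusions up to $j$ give $E_j(z)\le K_1^3E_j(y)$. So the induction on $j$ continues if $K\ge K_1^3/\eta$.
\end{proof}

\section{A priori bounds}\label{apriori}

This section proves the following form of Theorem \ref{bounds}.

\begin{thm}\label{apb}
As $r\to0$ through nice radii, uniformly over all landing orbits for $B_r$,
$$S_N(y)\le C/r,\qquad E_N(y)=o(1/r).$$
The landing branches are defined on $B_{31r/30}$ and satisfy the conclusion of Lemma \ref{koebe} on $[-r,r]$.
\end{thm}

Let $\Lambda\ge1$ be a parameter and put $w(x)=(1+\Lambda\eps(|x|))/|x|$. For any $r\le r_*$ and $y\in B_r$ define
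$$m_r(y)=\sup\sum_{j=1}^Nw(y_j)|Dg_j(y)|=\sup\big(S_N(y)+\Lambda E_N(y)\big),\qquad A(r)=\int_{B_r}m_r .$$
The supremum is over all backward orbits with $|y_j|\ge r$ for $j\ge1$. Note that $A(r_*)=0$.

\begin{lem}\label{balance}
The function $A$ is finite, and for $r'<r$
$$A(r')\le A(r)+\int_{r'}^rw(x)\,dx-\int_{r'}^r\min\{m_r(x),m_r(-x)\}\,dx.$$
\end{lem}

\begin{proof}
Let $L$ be the first entry map to $B_{r'}$. Cut a backward orbit that occurs in $m_{r'}(y)$ at its visits to $B_r$. For each visit $y_j$, the point $x=|y_j|$ lies in $[r',r)$ and satisfies $L(x)=y$. Different visits give different points $x$, because their entry times differ. Therefore
$$m_{r'}(y)\le m_r(y)+\sum_{x\in[r',r),\ L(x)=y}\frac{w(x)+\max\{m_r(x),m_r(-x)\}}{|DL(x)|}.$$
Integrate over $B_{r'}$ and change variables. Taking $r=r_*$ shows that $A$ is finite. The inequality follows because $\max+\min$ is the sum.
\end{proof}

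To use the last term we must carry a large value of $m_r$ to both sides of $0$. The next lemma provides the space that is needed near $\partial B_r$.

\begin{lem}\label{space}
Let $r$ be small and nice. If a landing orbit satisfies $rE_{N-1}(y)\le1$, then $g_N$ is defined on the $r/30$-neighborhood of $y$.
\end{lem}

\begin{proof}
We may assume $|y|\ge r/2$, say $y\ge r/2$. Let $b_0=1.1r$. Let $b_j\in[r,b_0]$ be maximal such that $g_j$ is defined on $[y,b_j)$, and put $b=b_N$. Call $j$ a {\it cut} if $b_j<b_{j-1}$. At a cut $g_j(b_j)=0$, so $\kappa[\hat g_{j-1}](b_j)=2t_j$.

Follow the quantity $\Delta(b,b_j)$ along the orbit. At a cut, replacing $b_{j-1}$ by $b_j$ lowers it by at most $2t_j$. Its final value is $0$. By Lemma \ref{mono},
\begin{equation}\label{cuts}
\kappa[u](b)-\kappa[u](b_0)\le2\sum_{\text{cuts}}t_j+\frac2r .
\end{equation}

At a cut, $f^j$ maps $[0,|g_j(0)|]$ monotonically onto $[0,b_j]$. Lemma \ref{top} forces $|g_j(0)|<b_j$. So the disjoint intervals $Z_j=g_j([0,y])$, for $j$ a cut, lie in $B_{b_0}\setminus B_r$ and have total length at most $0.2r$. By \eqref{schwarz} on $(0,b)$,
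$$t_j\le\frac{|Dg_j(y)|}r\le\frac{|Z_j|}r\Big(\kappa[u](b)-\kappa[u](0)+\frac2r\Big).$$
For small $r$ we have $\kappa[u](b_0)\le11/r$ and $|\kappa[u](0)|\le2.2/r$. Now \eqref{cuts} gives $0.6\,\kappa[u](b)\le15/r$. Hence $b-y\ge r/30$.
\end{proof}

\begin{lem}\label{harnack}
There are $\theta>0$ and $K_0\ge4$, independent of $\Lambda$, such that the following holds for all small $r$ and all $|x|\le r/2$.
\begin{enumerate}
\item[(i)] If $r$ is nice, then $m_r(x)\ge\theta\min\{\sup_{B_r}m_r,\ \Lambda/r\}$.
\item[(ii)] If $[r/K_0,r]$ contains no nice radius, then $m_r(x)\ge\theta\Lambda/r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be the constant of Lemma \ref{koebe} for $\delta=1/60$.

(i) Take a landing orbit of $y$. Stop it at the first $N$, if there is one, for which $r(S_N+\Lambda E_N)\ge\Lambda/(2K)$. Then $rE_{N-1}(y)\le1/(2K)$. By Lemma \ref{space}, Lemma \ref{koebe} applies to the convex hull of $y$ and $[-r/2,r/2]$. So the sums $S_N+\Lambda E_N$ at $x$ and at $y$ are comparable, with a constant independent of $\Lambda$.

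(ii) The nice radii form a closed subset of $(0,\infty)$ which accumulates at $0$. Let $(\alpha,\beta)\ni r$ be a complementary interval. Each of its points returns to $B_\beta$. The endpoints of a return domain give nice radii, so $(\alpha,\beta)$ lies in a single return domain, with return time $k$ say.

A point $z\in(\alpha,\beta)$ with $|f^k(z)|=z$ would be nice. If $|f^k(z)|>z$ throughout, all these points would be nice. Hence $|f^k(z)|<z$ on $(\alpha,\beta)$, and $f^k(\alpha)=\pm\alpha$.

The corresponding landing branch $\hat g=\hat g_{k-1}$ is defined on $B_\beta\supset B_r$ and satisfies $\hat g(f^k(z))=z^2$. Suppose that $rE_{k-1}(x)\le1/K$ along this branch. Then $\hat g$ has bounded distortion on $[-r/2,r/2]$, and it maps this interval over $[\alpha^2,r^2/4]$. So $|D\hat g|\ge r/C>3\alpha$ there, if $K_0$ is large. Since $\hat g(f^k(\alpha))=\alpha^2$, the interval between $0$ and $2f^k(\alpha)$ is mapped over $[0,4\alpha^2]$. Thus $f^k$ maps $[0,2\alpha]$ monotonically into $\pm[0,2\alpha]$, contrary to Lemma \ref{top}. Therefore $m_r(x)\ge\Lambda/(Kr)$.
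\end{proof}

\begin{proof}[Proof of Theorem \ref{apb}]
Put $M=8(1+2\log4K_0)/\theta$ and let $\Lambda\ge M$. Consider radii so small that $w(x)\le2/|x|$. By Lemmas \ref{balance} and \ref{harnack}, for each such $r$ there is $\alpha\in[r/K_0,r]$ with
$$A(\alpha/4)\le A(\alpha)+2\log4-\frac\theta8\min\{A(\alpha),\Lambda\}.$$
Also $A(\alpha)\le A(r)+2\log K_0$. Distinguishing the cases $A(\alpha)\ge M$ and $A(\alpha)<M$, we get
$$A(\alpha/4)\le\max\{A(r)-1,\ M+2\log4\}.$$
By iteration, $A(r)\le C_0=M+4\log4K_0$ for all sufficiently small $r$. The constant $C_0$ does not depend on $\Lambda$.

For nice $r$, integration of Lemma \ref{harnack}(i) gives $\theta\min\{r\sup m_r,\Lambda\}\le C_0$. So for every $\Lambda>\max\{M,C_0/\theta\}$ and all sufficiently small nice $r$,
$$r\big(S_N(y)+\Lambda E_N(y)\big)\le C_0/\theta .$$
Since $\Lambda$ is arbitrary, both estimates follow. Lemmas \ref{space} and \ref{koebe} give the last statement.
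\end{proof}

\section{Approximation of $R^nf$ by a quadratic-like map}\label{ql}

Write $p=p_n$, $V=V_n$, $\beta=\beta_n$ and $X_i=f^i(V)$. Let $g_{p-1}$ be the landing branch that follows this cycle backward from $X_p\subset V$ to $X_1$. Put
$$F_n(x)=\pm\frac{f^p(\beta x)}\beta,\qquad u_n(y)=\frac{\hat g_{p-1}(\pm\beta y)}{\beta^2},$$
with the sign chosen so that $F_n(\pm1)=-1$. Then $u_n(F_n(x))=x^2$.

\begin{lem}\label{count}
Let $b$ be a finite endpoint of the maximal interval on which $g_{p-1}$ is defined. Then $b^2\ge(3/2-o(1))\beta^2$, and $\hat g_{p-1}\le b^2$ on this interval.
\end{lem}

\begin{proof}
We have $g_m(b)=0$ for some $1\le m<p$. The interval between $0$ and $g_m(V)$ contains half of $V$. Hence $X_m$ lies between $V$ and its own endpoint $b=f^m(0)$. The map $f^p$ is not monotone on $X_m$, which gives the second statement.

For the first we use the smallest interval argument. The intervals $\pm X_i$, $0<i<p$, have disjoint interiors. Let $X_{m_0}$ be the closest to $0$, and let $X_j$ be the shortest of $X_1,\dots,X_p$. Let $T\supset X_1$ be the maximal interval to the right of $f(b)$ on which $f^{j-1}$ is monotone. A bounded component of $T\setminus X_1$ is of one of two kinds.
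\begin{itemize}
\item For some $k<j$, the map $f^{k-1}$ sends it onto the interval between $X_k$ and $0$. This interval contains half of $V$. It also contains one of $\pm X_{m_0}$, unless $k=m_0$.
\item It is the image of $(\beta,|b|]$. This interval contains one of $\pm X_m$. It also contains one of $\pm X_{m_0}$, which is a different interval unless $m=m_0$.
\end{itemize}
So its image under $f^{j-1}$ contains at least one of $X_1,\dots,X_p$, and at least two outside the exceptional cases.

The right component is exceptional only if $f^{m_0}(0)$ is the endpoint of $X_{m_0}$ nearer to $0$. The left one is exceptional only if it is the farther endpoint. They cannot both be exceptional. Hence $f^{j-1}(T)$ contains an interval $(a,d)$ that extends $X_j$ by $|X_j|$ on one side and by $2|X_j|$ on the other.

Take $y=f^j(\beta)$ as base point, and say $X_j=[y,z]$; the other case is symmetric. If $\varphi$ maps $(a,y)$, $(y,z)$, $(z,d)$ to intervals of lengths $l_1,l_2,l_3$, then
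$$\frac{\Delta[\varphi](z,d)}{-\Delta[\varphi](a,d)}=\frac{l_1l_3}{l_2(l_1+l_2+l_3)}.$$
For the identity this equals $1/2$, with numerator and denominator of order $1/|X_j|$. Pull back to $X_1$ and apply $u$. By Lemma \ref{mono}, the numerator does not decrease and the denominator does not increase, up to an error. By Theorem \ref{apb} the error is $o(1/|X_j|)$. At the end $l_2=\beta^2$, and one of $l_1,l_3$ is at most $b^2-\beta^2$. So $b^2/\beta^2-1\ge1/2-o(1)$.
\end{proof}

\begin{prop}\label{limits}
The sequence $F_n$ is precompact in $C^1([-1,1])$. There is $\mu>0$ such that every limit $F$ has negative Schwarzian derivative and is quadratic-like with modulus at least $\mu$. If the domains of the $u_n$ exhaust $\mathbb R$ along the subsequence, then $F$ is a quadratic polynomial.
\end{prop}

\begin{proof}
Step 1. Pass to a subsequence along which the domains of $u_n$ converge to an interval $J\supset B_{\sqrt{3/2}}$. By Theorem \ref{apb}, Lemma \ref{koebe} applies on each compact subinterval of $J$ that contains $[-1,1]$. There $u_n$ is a composition of copies of $u$ and of square roots. Rescale each factor to a diffeomorphism of $[0,1]$. The first copy of $u$ tends to the identity in $C^1$. The nonlinearities of the square roots have sum $O(\beta S_{p-1})=O(1)$. Those of the other copies of $u$ have sum $O(\beta E_{p-1})=o(1)$.

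The Sandwich Lemma \cite[\S9]{CMMT} says that, in a composition of bounded total nonlinearity, deleting a factor changes the result in $C^1$ by at most a constant times the nonlinearity of that factor. By approximation it applies to $C^{1+Lip}$ factors. So we may delete all copies of $u$.

Since $u_n(-1)=1$ and $u_n(F_n(0))=0$ with $F_n(0)>0$, a subsequence converges in $C^1$ to a nonconstant map $v$. As a limit of compositions of square roots and affine maps, $v$ is univalent on $\mathbb C_J$ and has nonnegative Schwarzian derivative. If $J=\mathbb R$ it is affine. The limit of $F_n$ is $F(x)=v^{-1}(x^2)$.

Step 2. Put $P=1.224<\sqrt{3/2}$ and $K=-v(1)\ge0$. We claim that $K<P$.

Let $c_j=F^j(0)$ and $c=c_1$. The point $0$ is not periodic for $F$, since otherwise it would be attracted to a cycle of $F_n$. Lemma \ref{top} therefore gives $c_2<0<c$. So $F$ has a zero $a\in(0,c)$. Also $c_3\le a$, since otherwise $F_n^2$ would map $[F_n^2(0),0]$ monotonically into itself.

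Suppose $K\ge P$, and let $M(y)=(c-y)/(P-y)$. With base point $c$, the function $\kappa[v](y)-1/(y-c)$ is nonincreasing, by Lemma \ref{mono} in the limit, and $\kappa[v](P)>0$. Hence
$$|Dv(c)|\,\frac{M}{v}=\frac1{P-c}-\phi M\quad\text{on }[-1,1],$$
where $\phi$ is positive and nonincreasing. So $v/M$ is nonincreasing on $[-1,c]$, and there it is at least $v(1)/M(1)\ge P(P-1)/(1-c)$. Write
$$a=sc,\qquad c_2=-tc,\qquad\gamma=\frac cP,\qquad\lambda=\frac{P-1}{c(1-c)}\ge0.896 .$$
The relations $v(0)=a^2$, $v(c_2)=c^2$ and $c_2^2=v(c_3)\ge v(a)$ give respectively
$$\lambda\le s^2<1,\qquad t(s^2-\gamma)\le1-s^2,\qquad t^2\ge\lambda\,\frac{1-s}{1-\gamma s}.$$
The first implies $s>0.946$ and $\gamma<0.541$. Eliminating $t$ from the other two, we obtain
$$0.896\,(0.896-\gamma)^2\le\lambda(s^2-\gamma)^2\le(1-s^2)(1+s)(1-\gamma s)\le0.208\,(1-0.946\gamma).$$
At $\gamma=0.541$ the left side exceeds $0.112$ and the right side is less than $0.102$. Their difference decreases on $[0,0.541]$. This contradiction proves the claim.

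Step 3. Choose $r$ with $\max\{1,K\}<r<P$. Let $-b\ge-\infty$ be the left endpoint of $J$. By Lemma \ref{count}, $-\sqrt v$ maps $\mathbb C_{(-b,c)}$ into itself. It fixes $-1$ and is not onto. The Schwarz Lemma gives $v(-r)<r^2$.

Let $D_\alpha$ be the set of points from which $(-1,1)$ is seen at an angle greater than $\alpha$. Put $Y=D_\alpha\cup\{|z|<r\}$, a star-shaped domain with $\overline Y\subset\mathbb C_J$. We show that for small $\alpha$
\begin{equation}\label{inside}
z\in\overline Y,\quad\zeta^2=v(z)\quad\Longrightarrow\quad\zeta\in Y.
\end{equation}
The points $\zeta$ that come from $|z|\le r$ form a compact set whose real points lie in $B_r$. This set lies in $Y$ if $\alpha$ is small.

Now let $z\in\overline{D_\alpha}$. By the Schwarz Lemma, $(-K,1)$ is seen from $\zeta^2$ at an angle at least $\alpha$. We may assume that $|\zeta|\ge r$ and that $\zeta$ lies in the open first quadrant. We have
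$$\frac{\zeta-1}{\zeta+1}=\frac{\zeta^2-1}{\zeta^2+K}\cdot\frac{\zeta^2+K}{(\zeta+1)^2}.$$
With $\omega=1/(\zeta+1)$, the imaginary part of the last factor is $2\operatorname{Im}\omega\,((1+K)\operatorname{Re}\omega-1)$. This is positive, because $\zeta$ lies outside the closed disk with diameter $[-1,K]$. So $\arg\frac{\zeta-1}{\zeta+1}>\alpha$, and \eqref{inside} holds.

Thus $F$ is quadratic-like with range $Y$. Condition \eqref{inside} is open in $v$, and the limits $v$ form a compact set. So the modulus is bounded below.
\end{proof}

\begin{lem}\label{second}
The function $D^2R^n\fo$ is the sum of a uniformly Lipschitz function and a term that tends to $0$ uniformly. The derivatives $Du_n$ are uniformly Lipschitz on compact subsets of $[-1,1]\setminus\{0\}$.
\end{lem}

\begin{proof}
On $H^{-1}(V)$ we have $\fo^p=\Psi^{-1}\circ(1-\fo)$, where $\Psi=\hat g_{p-1}\circ H$. The first factor $u\circ H$ of $\Psi$ is affine. So the nonlinearity of $\Psi$ is
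$$-\sum_j\frac{D(g_j\circ H)}{g_j\circ H}+O(E_{p-1}).$$
The partial compositions have nonlinearity $O(1/\beta)$, so the $j$-th term has derivative $O(t_j/\beta)$. After rescaling, the sum is therefore uniformly Lipschitz and the remainder tends to $0$. The rescaled map $1-\fo$ is asymptotic in $\dist_2$ to a quadratic polynomial. The domain of $R^n\fo$ corresponds to a definite part of $V$, since $F_n(0)$ is bounded below. This proves the first statement. The second follows from the same formula and \eqref{eps}.
\end{proof}

\section{Small scaling factors}\label{small}

For a nice interval $W$, let $W^0=W$ and let $W^{j+1}$ be the return domain of $W^j$ that contains $0$. The {\it central branch} is the first return map $G=f^q:W^1\to W$. Let $\ell\le\infty$ be the first index with $G(0)\notin W^\ell$. The levels $W^0,\dots,W^\ell$ form a {\it cascade} of length $\ell$.

Suppose $\ell<\infty$. A {\it block} consists of $j<\ell$ central returns to $W$ followed by one noncentral return. An orbit that starts in $W$ and ends at its first visit to $W^\ell$ is a succession of blocks. The inverse of a block is defined on $W$ and has its image in $W^j\setminus W^{j+1}$. The inverse of the $j$ central returns alone is defined on a component of $W\setminus\overline{W^1}$, because $G(0),\dots,G^{\ell-1}(0)\in W^1$.

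Suppose $p_{n+1}\ne2p_n$. Let $I^0\subset V_n$ be the symmetric interval bounded by the orientation reversing fixed point of $f^{p_n}$. The levels $I^0\supset I^1\supset\cdots$ form the {\it principal nest}, and they decrease to $V_{n+1}$. Starting from any level $W_0$, split the nest into cascades with top intervals
$$W_0\supset W_1\supset\dots\supset W_m,\qquad W_{i+1}=W_i^{\ell_i},\qquad\ell_m=\infty.$$
Let $r_i$ be the radius of $W_i$, let $r_{m+1}=\beta_{n+1}$, and let $\lambda_i=r_{i+1}/r_i$. Let $\tilde W_i$ be the level just before $W_i$. The orbit of $\partial W_i$ never returns to $\tilde W_i$.

\begin{prop}\label{start}
If $\lambda_0\to0$ along a sequence $n\to\infty$, then every limit of $F_{n+1}$ along this sequence is a quadratic polynomial.
\end{prop}

Let $z_i=f^{q_i}(0)$ be the first return of $0$ to $W_i$, and consider the landing orbit from $z_i$ back to $f(0)$. Define
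$$s_i=|D\hat g_{q_i-1}(z_i)|,\qquad R_i=\min_{0<j<q_i}\dist(0,g_j(W_i)),\qquad\sigma_i=\frac{s_i}{r_i},\qquad\Gamma_i=\frac{R_i}{s_i}.$$
We have $R_i\ge r_i$. For $i\ge1$ we have $R_i\le|z_{i-1}|$, so $B_{R_i}\subset\tilde W_i\subset W_{i-1}$. We shall show that $\Gamma_i$ stays large once it is large. In the next three proofs $W=W_i$, $q=q_i$ and $\ell=\ell_i$.

\begin{lem}\label{crude}
We have $\lambda_i^2\le(|W_i^1|/|W_i|)^2\le C\sigma_i$ and $\sigma_i\ge1/\Gamma_i$. For $i<m$,
\begin{enumerate}
\item[(i)] if $\lambda_i\le1/2$, then $\sigma_{i+1}\le C\lambda_i+o(1)$;
\item[(ii)] if $\Gamma_{i+1}\ge4$, then $\sigma_{i+1}\le C\Gamma_{i+1}^{-1/2}+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first statements follow from $R_i\ge r_i$ and the bounded distortion of $\hat g_{q-1}$ on $W$. Bounded distortion also gives $s_id\le Cr_{i+1}^2$, where $d=\dist(z_i,\partial W^{\ell-1})$. The branch $g$ from $z_{i+1}$ to $z_i$ maps $W$ into $W^{\ell-1}$. By \eqref{schwarz} and Theorem \ref{apb},
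$$s_{i+1}/s_i=|Dg(z_{i+1})|\le d\,\big(C/r_i+o(1/r_{i+1})\big).$$
This proves (i). For (ii), use (i) if $\lambda_i\le\Gamma_{i+1}^{-1/2}$. Otherwise use $\sigma_{i+1}\le1/(\lambda_i\Gamma_{i+1})$, which holds because $R_{i+1}\le r_i$.
\end{proof}

\begin{lem}\label{pull}
Let $1\le i<m$. Every landing branch $g_N$, $N\ge1$, for $W_{i+1}$ is defined on $B_{R_i}$, and $g_N(B_{R_i})$ does not meet $\partial W_i^j$ for $0\le j\le\ell_i$.
\end{lem}

\begin{proof}
Use induction on $N$. Suppose that the component of $f^{-1}(g_{N-1}(B_{R_i}))$ containing $y_N$ contains a point $x\in\partial W^j$. The orbit of $x$ can return to $B_{R_i}$ only at the times $q,2q,\dots,jq$, and these returns are central. So the first $q$ steps of the backward orbit follow the central branch. Then $y_q\in G^{-1}(W^\ell)\subset W^\ell$, a contradiction. In particular the component does not contain $0$.
\end{proof}

\begin{lem}\label{sharp}
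There is $\eta>0$ such that the following holds for every $M$, once $n$ is large. If $2\le i<m$, $\sigma_i\le\eta$ and $r_{i-1}\le Mr_{i+1}$, then $\Gamma_{i+1}\ge0.99\,\Gamma_i$. If in addition $R_i\le\eta R_{i-1}$, then $\Gamma_{i+1}\ge1.04\,\Gamma_i$.
\end{lem}

\begin{proof}
We write $\lesssim$ for an inequality up to a factor that is close to $1$ when $\eta$ is small and $n$ is large. Let $r=r_i$ and let $\varrho$ be the radius of $W^1$. By Lemma \ref{crude}, $\varrho/r$ is small. Consider the backward orbit from $z=z_{i+1}$ to $z_i$. Its error term is $o(1/r_{i+1})=o(1/R_i)$. Let $x\ne z$ be its point closest to $0$, let $g$ be the branch from $z$ to $x$, and put $t=|Dg(z)|/|x|$.

Step 1. We show that $\Gamma_i/\Gamma_{i+1}\lesssim R_it+o(1)$. By Lemma \ref{koebe} on $[-r/2,r/2]$, each pullback of $W_{i+1}$ along this orbit has length $O(\lambda_i|y_j|)$. The later pullbacks lie outside $W$. So $|x|\lesssim R_{i+1}$.

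The point $x$ lies in $W^{\ell-1}\setminus W^\ell$, so the orbit from $z_i$ to $x$ consists of whole blocks. Its inverse maps $W$ into $W$. Also $\rho_W(z_i)\ge\rho_W(x)\ge2/r$. Hence \eqref{schwarz} gives
$$s_{i+1}/s_i\le(1+o(1))|Dg(z)|+o(1).$$
The claim follows because $R_i/|x|\le M$.

Step 2. By Lemma \ref{pull}, the square $g^2$ is positive on $B_{R_i}$. So \eqref{schwarz} gives $2t\lesssim\rho_{B_{R_i}}(z)\lesssim2/R_i$. This proves the first statement.

Step 3. Let $R_i\le\eta R_{i-1}$. Let $y_N$, $N\ge1$, be the first point of the backward orbit in $W$, and put $y=|y_N|\in(\varrho,r)$ and $s=|D\hat g_{N-1}(z)|$. By Lemma \ref{pull}, $\hat g_{N-1}$ is defined on $B_{R_{i-1}}$ and maps $B_{R_i}$ into $(\varrho^2,r^2)$. By \eqref{two} it is almost affine on $B_{R_i}$. Therefore
$$sR_i\lesssim\min\{y^2-\varrho^2,\ r^2-y^2\}.$$
If $y_N=x$, then $2R_it=R_is/y^2\lesssim1$. Otherwise the branch from $y_N$ to $x$ is defined on $\pm(\varrho,r)$, and \eqref{schwarz} gives
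$$2R_it\lesssim\frac{R_is}{2y}\Big(\frac1{y-\varrho}+\frac1{r-y}\Big)+o(1)\lesssim\frac{y+\varrho}{2y}+\min\Big\{\frac y{2(r-y)},\frac{r+y}{2y}\Big\}.$$
If $y\le3\varrho$, the first term on the right is at most $1$ and the second is small. If $y\ge3\varrho$, the sum is at most $\frac23+\frac{1+\sqrt2}2<1.9$. So $R_it\lesssim0.95$ in all cases.
\end{proof}

\begin{proof}[Proof of Proposition \ref{start}]
The map $u_{n+1}$ is defined on $B_{1/\lambda_m}$. By Proposition \ref{limits} it suffices to show that $\lambda_m\to0$. By Lemma \ref{crude}, $\lambda_i\to0$ and $\Gamma_i\to\infty$ for each fixed $i\ge1$. So we may assume $m\to\infty$.

Fix a large $\Gamma$, and suppose that there is a first $i\ge1$ with $\Gamma_i<\Gamma$. Then $i$ is large and $\sigma_i>1/\Gamma$. Reading Lemma \ref{crude} backward, we find $r_{i-3}\le Mr_i$ with $M=M(\Gamma)$. By part (ii) of that Lemma, $\sigma_{i-1},\sigma_{i-2}\le\eta$ and $\lambda_{i-3}\le\eta^2$.

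So Lemma \ref{sharp} applies to $i-2$ and to $i-1$. Since $R_{i-1}/R_{i-3}\le\lambda_{i-3}\le\eta^2$, its second statement applies to at least one of them. Thus $\Gamma_i\ge\Gamma_{i-2}\ge\Gamma$, a contradiction. We conclude that $\Gamma_m\to\infty$, and $\lambda_m\to0$ by Lemma \ref{crude}.
\end{proof}

\section{Parabolic limits}\label{parabolic}

From now on quadratic-like maps are real and even, have connected Julia sets, and are normalized by $h(\pm1)=-1$. Their renormalizations $Rh$ are normalized in the same way. Convergence means convergence of germs with moduli bounded below. We write $\chi(h)=\nu$ if $h$ is hybrid equivalent to $x^2+\nu$. We use the following known results.

\begin{itemize}
\item[(Q1)] The kneading sequence of $x^2+\nu$ is monotone in $\nu$, and the multiplier of an attracting cycle is monotone on its window. Two parameters without attracting cycles and with the same kneading sequence are equal \cite{MS}, \cite{GS}, \cite{L2}.
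\item[(Q2)] Through each $h$ there is a path $h_\nu$, $\nu\in[-2,1/4]$, with $\chi(h_\nu)=\nu$, and $h_\nu$ is continuous in $(h,\nu)$. It consists of the maps with the external class of $h$ \cite{DH}, \cite{L3}, \cite{AL}.
\item[(Q3)] For all $\mu,\eta>0$ there is $i$ with the following property. If $h$ has modulus at least $\mu$ and its principal nest has more than $i$ cascades, then two consecutive levels within the first $i$ cascades have ratio less than $\eta$. This is the real form of the growth of the principal moduli \cite[Theorems I and III]{L2}.
\item[(Q4)] Among even analytic unimodal maps, the topological class of a map with negative Schwarzian derivative, a nondegenerate critical point and only repelling cycles is a real analytic submanifold \cite[Theorem A]{ALM}.
\item[(Q5)] Let $h,\tilde h$ be infinitely renormalizable, with moduli at least $\mu$ and $\chi(h)=\chi(\tilde h)$. Then the moduli of the $R^Nh$ are bounded below, and $\dist_0(R^Nh,R^N\tilde h)\le C\theta^N$. The bound and the constants $C$ and $\theta<1$ depend only on $\mu$ \cite{LS}, \cite{LY}, \cite{L4}, \cite{AL}.
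\end{itemize}

To avoid repeated extraction of subsequences, we take all limits in $k$ along a fixed free ultrafilter. A bounded sequence of integers is then constant. We usually omit the index $k$. A sequence of intervals is {\it definite} if their lengths do not tend to $0$.

Let $n_k\to\infty$, $f_k=F_{n_k}$ and $F=\lim f_k$. Let $\nu_k$ be the parameter with the combinatorics of $f_k$. The map $F$ has no attracting cycle, since such a cycle would persist and attract the critical point of $f_k$. The same holds for the parameter $\lim\nu_k$. So $\nu_k\to\chi(F)$ by (Q1).

Fix quadratic-like maps $h_k\to F$ with $\chi(h_k)=\nu_k$; they exist by (Q2). Let $h_{k,\nu}$ be the paths through them. A sequence $e=(e_k)$ is {\it admissible} if $e_k=f_k$, or if $e_k=h_{k,\nu_k'}$ with $\nu_k'\to\chi(F)$. Then $e_k\to F$ in $C^1$. By Lemma \ref{second}, the $De_k$ are uniformly Lipschitz away from $F^{-1}(0)$.

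\subsection{Finite words}
Suppose that $e_k$ has no renormalization of period $2$, and split its principal nest into cascades starting from $W_0=I^1$. A {\it landing word} for $W_i$ is the itinerary of a point up to its first visit to $W_i$. Its {\it domain} is the corresponding pullback of $W_i$. The {\it central word} of $W_i$ is the landing word of the critical value. A finite cascade is a {\it gate} if its length tends to infinity and the image of its central branch omits $0$.

We define {\it finite} sequences of words by induction. A landing word for $W_0$ is finite if its length is bounded. A landing word for $W_{i+1}$ consists of a landing word for $W_i$ followed by blocks, and each noncentral return consists of one iterate followed by a landing word for $W_i$. The word is finite if
\begin{itemize}
\item the number of blocks is bounded, and all the landing words for $W_i$ involved are finite;
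\item in each block the number $j$ of central returns is bounded, or else the cascade is a gate and $\ell_i-j$ is bounded.
\end{itemize}
Call $(f_k)$ {\it tame} if its first renormalization has period $2$, or if $m$ is bounded and all central words are finite. This property depends only on the combinatorics. It is a form of the essentially bounded combinatorics of \cite{L2}, \cite{LY}.

The passage through a gate is described by a real version of Lavaurs' theorem. Let $G$ be even, analytic, and increasing on $[0,\varrho]$. Suppose that $G(x)>x$ there, except at one point $\xi\in(0,\varrho)$ where $D^2G(\xi)\ne0$. Let $\phi_-$ be the Fatou coordinate on $(-\xi,\xi)$, and $\phi_+$ the one to the right of $\xi$. Let $G_k\to G$ in $C^1$, with $DG_k$ uniformly Lipschitz near $\xi$. Given $\ell\to\infty$, say that $(G_k)$ has {\it phase} $\tau$ if for all large fixed $j$
$$G_k^{\ell-j}(0)\to\phi_+^{-1}(\phi_-(0)+\tau-j).$$

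\begin{lem}\label{gate}
In this case, for every fixed $j$, the iterates $G_k^{\ell-j}$ converge in $C^1$ to the Lavaurs map $\phi_+^{-1}\circ(\phi_-+\tau-j)$, near each point at which the latter is defined. The passage near $\xi$ has uniformly bounded nonlinearity on a fixed fundamental domain.
\end{lem}

\begin{proof}
The images of a fundamental domain are disjoint. This bounds the distortion of the passage, and hence its nonlinearity. So the limit $L$ exists, and it commutes with $G$. The part of the passage that lies within $\eta$ of $\xi$ has distortion $1+O(\eta)$ on a fundamental domain. So do $\phi_\pm$ on fundamental domains within $\eta$ of $\xi$. Hence $\phi_+\circ L\circ\phi_-^{-1}$ is affine. It commutes with the unit translation, so it is a translation.
\end{proof}

Lavaurs maps are limits of compositions of iterates of $G$ and M\"obius maps. So they have nonpositive Schwarzian derivative if $G$ does.

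\begin{lem}\label{words}
Let $e$ be admissible. If the central word of $W_0$ is finite, then $W_0$ is definite. Suppose that $W_0$ is definite and that the central words of $W_j$, $j<i$, are finite. Then:
\begin{enumerate}
\item[(i)] The iterates along a finite landing word for $W_i$ converge in $C^1$ near the closure of the pullback of $\tilde W_i$. The limit is a composition of $F$ and of Lavaurs maps of the earlier gates.
\item[(ii)] A landing word for $W_i$ with a definite domain is finite.
\item[(iii)] If the central word of $W_i$ is finite, then $W_i$ is definite and $\lim W_i\Subset\lim\tilde W_i$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $I^0\setminus I^1$ contains an interval that $e_k^2$ maps onto $I^0$. So $\lim I^1\Subset\lim I^0$. If $0$ returns to $I^1$ at a bounded time $q$, then the component of $e_k^{-q}(I^0)$ containing $0$ is definite, and it lies in $I^1$. This proves the first statement and (iii) for $i=0$. Statement (i) is trivial for $i=0$.

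A definite domain of a word of unbounded length would give a homterval of $F$ whose orbit avoids $\lim I^1$. But every homterval of $F$ is attracted to a cycle whose immediate basin contains $0$, and the component of this basin around $0$ lies in $\lim I^1$. This proves (ii) for $i=0$.

Assume the Lemma for $i$, with a finite central word, and write $W=W_i$, $\ell=\ell_i$. The pullback of $\tilde W_i$ along a return to $W$ does not meet $\partial W$. The limit maps have nonpositive Schwarzian derivative. By the classical Koebe principle, the limits of the definite return domains have uniformly bounded hyperbolic length in $\lim W$. In particular $\lim W^1\Subset\lim W$. The central branches converge to a map $G$ with negative Schwarzian derivative. We may assume that it is increasing for $x>0$.

Suppose $\ell\to\infty$. If the cascade is not a gate, then $G(0)\le0$, and the levels $W^j$ converge uniformly to the interval bounded by a repelling fixed point. Then $W^j\setminus W^{j+1}$ is definite only for bounded $j$. If the cascade is a gate, then $G(x)\ge x$ with equality somewhere. By negative Schwarzian derivative there is only one point $\xi$ of equality, and $D^2G(\xi)\ne0$. The orbit of $\xi$ avoids $0$, so Lemma \ref{gate} applies, with some finite phase. Then $W^j\setminus W^{j+1}$ is definite only if $j$ or $\ell-j$ is bounded. In all cases the finite blocks converge, which gives (i) for $i+1$.

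Take a landing word for $W_{i+1}$ with a definite domain. Its initial landing word for $W$ is finite, and so it maps the domain to a definite interval. By the previous paragraph and the induction hypothesis, the first block is then finite and again has a definite image. The same follows for each further block. The limit inverse of a finite block contracts the hyperbolic metric of $\lim W$ by a uniform factor, since its image has bounded hyperbolic length. So the number of blocks is bounded. This proves (ii).

Finally, let the central word of $W_{i+1}$ be finite. A finite product of blocks takes $z_i$ into $W^\ell\subset W^1$. The corresponding pullback of $W$ lies in $W^{\ell-1}\setminus W^\ell$. It contains a definite neighborhood of $z_i$, because the blocks converge. Hence $\lim W^\ell\Subset\lim W^{\ell-1}$, and $W^\ell$, the central preimage of $W^{\ell-1}$, is definite.
\end{proof}

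\begin{rem}\label{stable}\rm
The limits of the levels and of the central branches are thus determined by $F$, the words and the phases. Suppose that the central words of $e$ are finite down to $W_i$, and that the return to $W_i$ is central or the next central word is finite. Then $\lim z_i$ is interior to $\lim W_i$. So before this return the limit critical orbit meets no boundary point of a level down to $W_i$, and all inclusions that define the words are strict in the limit.

Consequently, let $e'$ be admissible, with the combinatorics of $e$ down to the top of the last gate before $W_i$, and with the phases of $e$ up to and including that gate. Then $e'$ has the same combinatorics and the same limits as $e$ down to $W_i$. If there is no such gate, this holds for every admissible $e'$.
\end{rem}

\subsection{Rigidity of the phases}
Call a cascade of $(f_k)$ {\it long} if it is a gate or the last cascade. Let the cascade of $W_i$ be long. A sequence $e_k=h_{k,\nu_k'}$ {\it follows} $(f_k)$ at $W_i$ if
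\begin{itemize}
\item its nest has the same combinatorics down to $W_i$, including the central word of $W_i$;
\item for each fixed $j$, the first $j$ returns of $0$ to $W_i$ are central and lie on the same sides of $0$ as for $f_k$;
\item the central branch has no cycle of bounded period whose multiplier tends to a point of $(-1,1)$.
\end{itemize}
The sequence $(h_k)$ has these properties.

If two sequences of parameters follow $(f_k)$, then so does every sequence between them. For the first two conditions this is the monotonicity of the kneading sequence. For the third, the center of the window of such a cycle cannot lie between the two parameters, by the second condition. By (Q1), one of the two would then have a multiplier of even smaller modulus.

\begin{lem}\label{phase}
Let the cascade of $W_i$ be long, and let the central words of $(f_k)$ be finite down to $W_i$.
\begin{enumerate}
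\item[(i)] Every sequence that follows $(f_k)$ at $W_i$ is admissible and has the phases of $(f_k)$ at all earlier gates.
\item[(ii)] If this cascade is a gate, then for every $\tau\in\mathbb R$ some sequence $e^\tau$ follows $(f_k)$ at $W_i$ and has phase $\tau$ there, relative to the length $\ell$ of the gate of $f_k$.
\end{enumerate}
\end{lem}

\begin{proof}
We first deduce (ii) from (i). As $\nu$ runs through the interval with the given combinatorics down to $W_i$, the critical value of the central branch runs across $W_i$. So there is a parameter where this branch has a saddle-node fixed point, and one where the gate has length $\lfloor\ell/2\rfloor$. Both sequences follow $(f_k)$. By (i), all sequences between them have the same limit central branch as $(f_k)$. The intermediate value theorem, applied to $G_k^{\ell-j}(0)$, gives every phase.

We prove (i) by induction on the long cascades. For the first one, the return time to $W_i$ is bounded. The limit of the sequence then has no attracting cycle and has the kneading sequence of $F$. So the sequence is admissible by (Q1).

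Now let $W_{i'}$ be the top of the last gate before $W_i$, and let $\tau_0$ be the phase of $(f_k)$ there. A sequence that follows $(f_k)$ at $W_i$ also follows it at $W_{i'}$. By induction, only its phase at this last gate is in question. Let $\Sigma$ be the set of phases that occur. We must show that $\Sigma=\{\tau_0\}$.

By Remark \ref{stable}, $e^{\tau_0}$ has the same limit central branch at $W_i$ as $(f_k)$. This branch has no attracting cycle, so $\tau_0\in\Sigma$. The set $\Sigma$ is an interval, by the intermediate value theorem. It is bounded, because the length of the gate is prescribed. It is closed, by a diagonal argument.

Suppose that $\Sigma$ is not a point, and let $\tau_*$ be an endpoint. By Remark \ref{stable} and a diagonal argument, $e^\tau$ has the prescribed combinatorics down to $W_i$ for all $\tau$ near $\tau_*$. By Lemma \ref{words}, its limit central branch $G_\tau$ is a fixed composition of $F$ and of Lavaurs maps. So $G_\tau$ depends analytically on $\tau$. It has negative Schwarzian derivative and a nondegenerate critical point.

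For $\tau\in\Sigma$, the map $G_\tau$ has the kneading sequence of $G_{\tau_0}$ and no attracting cycle. Near $\tau_*$ this is an analytic condition on $\tau$, as we check in three cases.
\begin{itemize}
\item The kneading sequence is periodic. A cycle of $G_{\tau_0}$ attracting from both sides would trap the critical orbit of $f_k$. So the kneading sequence is that of a saddle-node, which is nondegenerate by negative Schwarzian derivative. Its persistence is one analytic equation.
\item The critical value is mapped to the orientation preserving fixed point. This is again one analytic equation.
\item In the remaining case, apply (Q4) to $G_\tau$ on its invariant interval.
\end{itemize}
The condition holds on one side of $\tau_*$, hence on both. But then $e^\tau$ follows $(f_k)$ at $W_i$ for all $\tau$ near $\tau_*$. This contradicts the choice of $\tau_*$.
\end{proof}

\begin{prop}\label{step}
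If $(f_k)$ is tame, then $\lim F_{n_k+1}=\lim Rh_k$. Otherwise $\lim F_{n_k+1}$ is a quadratic polynomial.
\end{prop}

\begin{proof}
For period $2$ the first statement is clear. In the other tame cases, $(h_k)$ follows $(f_k)$ at $W_m$. By Lemmas \ref{phase} and \ref{words}, the two sequences have the same limit central branch at $W_m$. Both renormalizations converge to this branch, rescaled by its repelling orientation preserving fixed point.

Suppose that $(f_k)$ is not tame. By Proposition \ref{start}, it suffices to find a cascade whose factor $\lambda$ tends to $0$. If $W_0$ is not definite, take the cascade that starts at $I^0$. So assume that $W_0$ is definite.

Suppose that for some fixed $i$, taken minimal, the central word of $W_i$ is not finite. If $W_i$ is not definite, then $\lambda_{i-1}\to0$. If it is, then $W_i^1$ is not definite by Lemma \ref{words}(ii), and $\lambda_i\to0$.

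In the remaining case $m\to\infty$, and the central word of $W_i$ is finite for each fixed $i$. By Lemma \ref{phase} and Remark \ref{stable}, some admissible sequence of quadratic-like maps has the same limit nest as $(f_k)$ down to $W_i$. By (Q3), $\min_{j<i}\lim\lambda_j$ tends to $0$ as $i\to\infty$. So $\lambda_{j_k}\to0$ for a suitable sequence $j_k$.
\end{proof}

\section{Convergence}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F_n$ and $\tilde F_n$ be the maps of \S\ref{ql} for the two given maps. We first show that $\dist_1(F_n,\tilde F_n)\to0$. Take any sequence $n_k\to\infty$, and for $j\ge0$ put
$$F^{(j)}=\lim F_{n_k-j},\qquad\tilde F^{(j)}=\lim\tilde F_{n_k-j}.$$
We must show that $F^{(0)}=\tilde F^{(0)}$. By Proposition \ref{limits}, all these maps are quadratic-like with modulus at least some $\mu>0$. Since the combinatorics agree, $\chi(F^{(j)})=\chi(\tilde F^{(j)})$, and $(F_{n_k-j})_k$ is tame if and only if $(\tilde F_{n_k-j})_k$ is.

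Suppose that these sequences are tame for $j=1,\dots,N$. By (Q2), choose quadratic-like maps $h_k\to F^{(N)}$ and $\tilde h_k\to\tilde F^{(N)}$ with the combinatorics of $F_{n_k-N}$. By the bound on the moduli in (Q5), Proposition \ref{step} can be applied $N$ times. It gives
$$R^Nh_k\to F^{(0)},\qquad R^N\tilde h_k\to\tilde F^{(0)}.$$

If this is possible for every $N$, then (Q5) gives $\dist_0(F^{(0)},\tilde F^{(0)})\le C\theta^N$ for every $N$, and the two maps are equal. Otherwise take the largest such $N\ge0$. By Proposition \ref{step}, $F^{(N)}$ and $\tilde F^{(N)}$ are normalized quadratic polynomials. They have the same parameter, so they are equal. We can then take $h_k=\tilde h_k$, and again $F^{(0)}=\tilde F^{(0)}$.

The map $R^n\fo$ is conjugate to the restriction of $F_n$ to $[F_n^2(0),F_n(0)]$ by a rescaling of $H$. This conjugacy is asymptotically affine in $C^1$. Hence the renormalizations of the two original maps are asymptotic in $\dist_1$. By Lemma \ref{second}, the difference of their second derivatives is uniformly Lipschitz up to a term that tends to $0$. Its integral over any interval tends to $0$ uniformly, so the difference itself tends to $0$ uniformly. This is convergence in $\dist_2$.
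\end{proof}

\end{document}
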